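\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Pd}{\mathbb{P}}
\newcommand{\Ed}{\mathbb{E}}
\newcommand{\prob}{\mathsf{P}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\var}{\mathsf{var}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gap}{gap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Kawasaki dynamics in a random field]{Planar Kawasaki dynamics in a random field:\\ diffusive relaxation at every temperature}
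\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\begin{abstract}
The random field Ising model at fixed magnetization is the basic lattice model of a fluid in a porous medium, and the Kawasaki dynamics is its natural conservative time evolution. At low temperature and without random field the planar system separates into two phases, and its relaxation time in a box of side $L$ can be exponentially large in $L$. A Gaussian field of any strength is known to suppress phase coexistence in two dimensions. However, it leaves arbitrarily large ordered regions, so the uniform mixing conditions under which the Kawasaki dynamics is understood fail. We prove that, at every temperature and for every strength of the field, the relaxation time is almost surely of order $L^2$, with no logarithmic correction. The estimate is uniform in the boundary condition and in densities bounded away from $0$ and $1$. We also show that the canonical measure exhibits no phase separation, down to polylogarithmic scales. The proof combines the decay of the averaged boundary influence with quenched local limit estimates and with a random reservoir of sites that feel neither the field nor their neighbors.

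\smallskip
\noindent\emph{AMS subject classification (2020 MSC)}: 60K35, 60K37, 82B44, 82C20
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The lattice gas in a random field}

Let $\eta:=\{\eta_x\}_{x\in\Z^2}$ be independent standard Gaussian variables, with law $\Pd$ and expectation $\Ed$. Fix a coupling constant $J>0$ and a disorder strength $\eps>0$. The inverse temperature is absorbed in these two numbers.

A configuration in a finite set $D\subset\Z^2$ is an element $\sigma\in\{0,1\}^D$. We write $\sigma_A$ for its restriction to $A$, $|\sigma_A|$ for the number of particles in $A$, and $\hat\sigma_x:=2\sigma_x-1$ for the spins. A \emph{boundary condition} is any $\tau\in[-1,1]^{\Z^2\setminus D}$, so plus, minus and free boundary conditions are included. With the convention $\hat\sigma_y:=\tau_y$ for $y\notin D$, the energy is
\begin{equation*}
H_D^\tau(\sigma):=-J\sum_{\substack{\{x,y\}:\,x\sim y\\ \{x,y\}\cap D\neq\emptyset}}\hat\sigma_x\hat\sigma_y-\eps\sum_{x\in D}\eta_x\hat\sigma_x\,.
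\end{equation*}
The \emph{grand canonical measure} $\mu^\tau_{D,\lambda}$ with chemical potential $\lambda\in\Rl$ is the probability proportional to $\exp(-H_D^\tau(\sigma)+\lambda|\sigma|)$. It is the random field Ising model with an additional uniform field $\lambda/2$. We are interested in the \emph{canonical measure} with $N$ particles in the box $\Lambda:=\{1,\dots,L\}^2$,
\begin{equation*}
\nu=\nu^\tau_{L,N}:=\mu^\tau_{\Lambda,\lambda}\big[\,\cdot\,\big|\,|\sigma|=N\big]\,,
\end{equation*}
which does not depend on $\lambda$. The field is quenched: all results concern $\Pd$-almost every $\eta$.

\subsection{The Kawasaki dynamics}

Let $\sigma^{xy}$ be obtained from $\sigma$ by exchanging the values at $x$ and $y$, and put $\nabla_{xy}f(\sigma):=f(\sigma^{xy})-f(\sigma)$. The Kawasaki dynamics performs the exchange along each edge $e$ of $\Lambda$ at rate $\min\{1,\nu[\sigma^e]/\nu[\sigma]\}$. It is reversible for $\nu$, with Dirichlet form
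\begin{equation*}
\cD(f):=\sum_e\cD_e(f)\,,\qquad \cD_e(f):=\frac12\sum_\sigma\min\big\{\nu[\sigma],\nu[\sigma^e]\big\}\big(\nabla_ef(\sigma)\big)^2\,.
\end{equation*}
Heat bath rates would change $\cD$ by at most a factor $2$. The \emph{relaxation time} is the inverse of the spectral gap
\begin{equation*}
\gap^\tau_{L,N}:=\inf\big\{\cD(f)/\var_\nu[f]:\ f\text{ not constant}\big\}\,.
\end{equation*}

\subsection{The pure model and the rounding effect}

When $\eps=0$ there are two very different behaviors. Under a strong spatial mixing condition, in particular at high temperature, the gap is of order $L^{-2}$ \cite{LY,CM00}. Below the critical temperature, at densities between those of the two phases, the canonical measure concentrates on configurations with a macroscopic interface. With free boundary condition the gap is then exponentially small in $L$ \cite{CCM}.

When $\eps>0$ there is a single infinite volume Gibbs measure for all $J$ and $\lambda$. This was predicted by Imry and Ma \cite{IM} and proved by Aizenman and Wehr \cite{AW}. Moreover, the influence of the boundary on a spin decays exponentially after averaging over the field \cite{DX,AHP}. It is therefore natural to ask whether the random field restores diffusive relaxation at low temperature.

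Averaged decay does not by itself answer this question. For large $J$ the field is almost constant on arbitrarily large squares, the \emph{Griffiths regions}, in which the system orders. No mixing condition holds uniformly in space, and the spectral gap is sensitive to the worst region and to the worst configuration.

\subsection{Main results: diffusive gap and absence of phase separation}

Our main theorem gives a positive answer, with the sharp order of magnitude.

\begin{theorem}\label{th:gap}
For every $J>0$, $\eps>0$, and $\delta\in(0,1/2)$ there exists a constant $C$ such that the following holds for $\Pd$-a.e.\ $\eta$: for all sufficiently large $L$, all boundary conditions $\tau$, and all integers $N\in[\delta L^2,(1-\delta)L^2]$
\begin{equation*}
\frac{1}{CL^2}\le\gap^\tau_{L,N}\le\frac{C}{L^2}\,.
\end{equation*}
\end{theorem}

An arbitrarily weak random field thus lowers the relaxation time in the coexistence region from exponential to quadratic, and Griffiths regions do not affect its order. The static counterpart is that the macroscopic interface disappears, together with every droplet of more than polylogarithmic size.

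\begin{theorem}\label{th:flat}
For every $J>0$, $\eps>0$, $\delta\in(0,1/2)$, and $\gamma>0$ and for $\Pd$-a.e.\ $\eta$
\begin{equation*}
\lim_{L\uparrow\infty}\ \sup_{\tau}\ \sup_{\delta L^2\le N\le(1-\delta)L^2}\ \nu^\tau_{L,N}\bigg[\max_{A}\Big|\frac{|\sigma_A|}{|A|}-\frac{N}{L^2}\Big|>\gamma\bigg]=0\,,
\end{equation*}
where $A$ runs over the squares in $\Lambda$ of side at least $(\log L)^{21}$.
\end{theorem}

\subsection{Earlier work, methods, and open problems}

\subsubsection{Conservative dynamics with disorder}
To our knowledge, a gap of order $L^{-2}$ for a disordered lattice gas was available only under uniform mixing or when the grand canonical measure is a product over finite sets. The second class contains particles with exclusion only, i.e., $J=0$, in a bounded field \cite{Caputo,FM,Quastel}. It also contains the bond diluted Ising model below the percolation threshold, treated by Cancrini and Martinelli \cite{CM01}, whose result is the closest to ours. The recent bounds for Kawasaki dynamics on general graphs \cite{BBD,KPPY} need a high enough temperature or a large enough magnetization.

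For the non-conservative Glauber dynamics, El Alaoui, Eldan, Gheissari, and Piana \cite{EEGP} deduce from averaged decay a weak Poincar\'e inequality. They obtain a full one under a stronger mixing assumption, which they verify at large disorder.

\subsubsection{About the proof}
We first freeze the spins on a sparse grid, avoiding the places where the field is unfavorable. This cuts the box into small pieces that interact only through the particle number, and it loses at most half of the variance of any function. We then extract a random set of \emph{free sites}, on which the canonical measure is exactly uniform. The free sites act as a reservoir that decouples the pieces, and they carry particles across the box at the diffusive cost. A piece may need a time $L^{o(1)}$ to relax. The point is that this factor multiplies only exchanges with nearby free sites. Exchanges at long distance are weighted by the variances of the particle numbers in the pieces, and these variances are self-averaging.

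Several ideas are borrowed. The control of correlations along a frozen line follows the planar argument of Martinelli, Olivieri, and Schonmann \cite{MOS}. Characteristic functions are bounded by conditioning, as in Dobrushin and Tirozzi \cite{DT}. Estimates are transferred to the constrained measure by tuning the chemical potential in a quenched local limit theorem, as Giacomin and Zamparo \cite{GZ} do for pinning models. Local limit estimates are used to bound influences under a size constraint in \cite{CM00,JMPV}. The induction in Lemma~\ref{lem:tensor} is of the type introduced by Carlen, Carvalho, and Loss \cite{CCL} (see also \cite{Caputo}), and free sites are a version of the Bernoulli part decomposition \cite{McD}.

\subsubsection{Open problems}
We do not cover densities that tend to $0$ or $1$. We do not prove a logarithmic Sobolev inequality either, so we do not identify the order of the mixing time. Finally, Lemma~\ref{lem:good} uses planarity in an essential way, and we do not know whether averaged decay suffices in higher dimensions.

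\subsection{Organization of the paper and conventions}

Section~\ref{sec:pieces} constructs the grids and the pieces. Section~\ref{sec:constraint} contains the local limit estimates, the reduction to a frozen grid, and the proof of Theorem~\ref{th:flat}. Section~\ref{sec:reservoir} introduces the free sites and proves Theorem~\ref{th:gap}.

From now on $J$, $\eps$, and $\delta$ are fixed and $L$ is large. Positive constants $c,C$ and the terms $O(\cdot)$ and $o(\cdot)$ depend on these three parameters only. We set
\begin{equation*}
a_0:=\sqrt{8/\delta}\,,\quad\theta:=2^{-8}\delta\,\ee^{-8J-2\eps a_0}\,,\quad a_1:=2/\sqrt\theta\,,\quad\lambda_*:=8J+2\eps a_1+\log(2/\theta)\,,
\end{equation*}
and we use the scales
\begin{equation*}
r:=\lfloor(\log L)^{1/10}\rfloor\,,\qquad s:=(\log L)^{5/4}\,,\qquad R:=\lfloor(\log L)^{20}\rfloor\,,\qquad V:=L^2\,.
\end{equation*}
The box $\Lambda$ is partitioned into rectangles with sides in $[R,2R]$, called \emph{blocks}. Distances between sites refer to the maximum norm, and $D(x,k)$ is the square of radius $k$ around $x$. Configurations are compared in Hamming distance, and $\cW$ is the associated Kantorovich distance between measures.

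By Hoeffding's inequality we mean the following statement \cite{Janson}. If $X_1,\dots,X_n$ take values in $[0,b]$ and have a dependency graph with degrees less than $\Delta$, then their sum differs from its mean by more than $u$ with probability at most $2\exp(-2u^2/(\Delta nb^2))$.

\section{Cutting the box into independent pieces}\label{sec:pieces}

\subsection{Decay of the boundary influence}

Put
\begin{equation*}
m_x^\lambda(k):=\mu^+_{D(x,k),\lambda}[\sigma_x]-\mu^-_{D(x,k),\lambda}[\sigma_x]\,,\qquad m_x(k):=\sup_{|\lambda|\le\lambda_*}m_x^\lambda(k)\,.
\end{equation*}
We recall two consequences of monotonicity. If $D(x,k)\subset D$, then $\mu^\tau_{D,\lambda}[\sigma_x]$ lies between the two terms that define $m_x^\lambda(k)$. Moreover, any two measures $\mu^\tau_{D,\lambda}$ and $\mu^{\tau'}_{D,\lambda}$ can be sandwiched between the minus and the plus measure. This gives a coupling in which
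\begin{equation}\label{eq:sandwich}
\prob[\sigma_x\ne\sigma'_x]\le m^\lambda_x(k)\qquad\text{whenever }D(x,k)\subset D\,.
\end{equation}

The only deep input that we need is \cite[Theorem 1.1]{AHP} (see also \cite{DX} for $\lambda=0$).

\begin{theorem}\label{th:input}
For every $J>0$, $\eps>0$, and $\lambda\in\Rl$ the expectation $\Ed[m_0^\lambda(k)]$ decays exponentially in $k$.
\end{theorem}

We use it in the following uniform version.

\begin{lemma}\label{lem:decay}
For all $x$ and $k\ge0$ we have $\Ed[m_x(k)]\le C\ee^{-c\sqrt k}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
Let $\Gamma$ be the set of the at most $24k$ sites at distance $2k+1$ from the origin. In $D(0,4k)$ the conditional mean of $\sigma_0$ given $\sigma_\Gamma$ does not depend on the boundary condition, and it oscillates by at most $m^\lambda_0(k)$. Thus \eqref{eq:sandwich} gives
\begin{equation*}
m_0^\lambda(4k)\le m_0^\lambda(k)\sum_{z\in\Gamma}m_z^\lambda(k)\,,
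\end{equation*}
and the two factors are independent. So $u_\lambda(k):=96k\,\Ed[m_0^\lambda(k)]$ satisfies $u_\lambda(4k)\le u_\lambda(k)^2$. By Theorem~\ref{th:input} and continuity, each chemical potential has a neighborhood on which $u_\lambda(k_0)\le1/2$ for some $k_0$. Iteration, monotonicity of $m^\lambda_0(k)$ in $k$, and compactness give $\Ed[m_0^\lambda(k)]\le C\ee^{-c\sqrt k}$ for all $|\lambda|\le\lambda_*$. Since $|\partial_\lambda m_0^\lambda(k)|\le2(2k+1)^2$, we conclude by summing over a net of values of $\lambda$ with mesh $\ee^{-c\sqrt k/2}$.
\end{proof}

\subsection{Grids and good sites}

Fix $t\in\{0,\dots,r-1\}$. The \emph{lines} are the rows and columns of $\Z^2$ whose coordinate belongs to
\begin{equation*}
\{0,L+1\}\cup\big((t+r\Z)\cap[r,L+1-r]\big)\,.
\end{equation*}
Consecutive parallel lines are at a distance between $r$ and $2r$, and a site of $\Lambda$ lies on a line for at most two values of $t$. We write $d_x$ for the distance from $x$ to the lines. The lines cut $\Lambda$ into rectangles, the \emph{cells}. The \emph{closure} of a cell is the set of sites within distance $1$ of it.

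Lemma~\ref{lem:decay} says nothing about sites close to a frozen line. The next result deals with them.

\begin{lemma}\label{lem:good}
Each site $y\in\Lambda$ on the lines can be declared \emph{good} or \emph{bad}, depending only on the field in $D(y,r/3)$, in such a way that:
\begin{enumerate}[leftmargin=0.8cm,label=(\roman*)]
\item $\Pd[y\text{ is bad}\,]\le\exp(-cr^{1/20})$;
\item if $G\subset\Lambda$ is any subset of the lines, $y\in G$ is good, $|\lambda|\le\lambda_*$, and $\tau,\tau'$ differ only at $y$, then the marginals of $\mu^\tau_{\Lambda\setminus G,\lambda}$ and $\mu^{\tau'}_{\Lambda\setminus G,\lambda}$ outside $D(y,5r^{1/10})$ are at total variation distance at most $\exp(-cr^{1/20})$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:good}]
Put $\ell:=\lfloor r^{1/20}\rfloor$. For $1\le i\le\ell$ let $\Gamma_i$ be the set of sites at distance $5i\ell$ from $y$, and let $A_i$ be the set of sites within distance $\ell$ of $\Gamma_i$. The annuli $A_i$ are disjoint. At most one horizontal and one vertical line meet $D(y,r/3)$, and one of them contains $y$. We discard the index $i$, if there is one, for which the distance from $y$ to the other line is within $2\ell$ of $5i\ell$. For the other indices the lines meet $A_i$ only by crossing it perpendicularly, in at most four places.

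Given a constant $k$, let $U_i$ be the set of sites on the lines within distance $k$ of $\Gamma_i$, so that $|U_i|\le4(2k+1)$. For $x\in\Gamma_i$ put $k_x:=\min\{\ell,\max\{k,d_x-1\}\}$. The square $D(x,k_x)$ is contained in $A_i$ and meets the lines only in $U_i$. At most eight sites of $\Gamma_i$ have a given value of $d_x\le\ell+1$, so Lemma~\ref{lem:decay} gives
\begin{equation*}
\Ed\bigg[\sum_{x\in\Gamma_i}m_x(k_x)\bigg]\le Ck\ee^{-c\sqrt k}+C\sum_{j>k}\ee^{-c\sqrt j}+C\ell^2\ee^{-c\sqrt\ell}\,.
\end{equation*}
We fix $k$ so that this is at most $1/20$ for large $L$. Call a retained index $i$ \emph{screening} if $\sum_{x\in\Gamma_i}m_x(k_x)\le1/2$. These events are independent and have probability at least $9/10$. We declare $y$ good if there are at least $\ell/2$ screening indices, and (i) follows.

\smallskip

\noindent\textit{Part (ii).} Let $\Pi$ be the union of $G$ and the frame $\{0,\dots,L+1\}^2\setminus\Lambda$. We adjoin to the system the sites of $D(y,r/3)$ that lie beyond the frame. This does not affect the law inside $\Lambda$. The restrictions of $\sigma$ to the sets $\Gamma_i\setminus\Pi$ form a Markov chain, with the value at $y$ as initial state. Given the last state, the law of the spins beyond $\Gamma_\ell$ does not depend on the value at $y$. It is therefore enough to prove that each screening index contracts total variation distance by a fixed factor.

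Let $\alpha$ and $\alpha'$ be the laws of $\sigma_{\Gamma_i\setminus\Pi}$ given two configurations outside $A_i$. Let $\tilde\alpha$ and $\tilde\alpha'$ be the same laws when the spins in $U_i\cap\Pi$ are no longer frozen. By \eqref{eq:sandwich}, $\tilde\alpha$ and $\tilde\alpha'$ are at total variation distance at most $1/2$. Changing the frozen values in $U_i\cap\Pi$ changes the energy of the other spins by at most $8J|U_i|$, and $\tilde\alpha$ is a mixture over such values. Hence $\alpha\ge\kappa\tilde\alpha$, and likewise $\alpha'\ge\kappa\tilde\alpha'$, with $\kappa:=\ee^{-64J(2k+1)}$. So $\alpha$ and $\alpha'$ are at distance at most $1-\kappa/2$.
\end{proof}

\subsection{The pieces}

The \emph{grid} $G=G_t$ is the set of good sites. Note that $|G|\le CV/r$. A cell is bad if its closure contains a bad site, and good otherwise. Two bad cells are adjacent if their closures meet. We partition $\Lambda\setminus G$ into \emph{pieces} $P_1,\dots,P_M$ as follows. Each good cell is a piece. Each connected family of bad cells gives one piece, made of the sites of $\Lambda\setminus G$ in the closures of its cells.

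Two neighboring sites always lie in the closure of a common cell, so no edge joins distinct pieces. The pieces are thus independent under $\mu^\tau_{\Lambda\setminus G,\lambda}$. For a piece or a cell $P$ we define
\begin{equation*}
v(P):=\max\Big\{r^2,\ \sup\var_{\mu^\tau_{P,\lambda}}\big[|\sigma|\big],\ \frac1r\sup\var_{\mu^\tau_{P,\lambda}}[\phi]\Big\}\,,
\end{equation*}
the suprema being over all $\tau$, all $|\lambda|\le\lambda_*$, and all $1$-Lipschitz functions $\phi$. We put $v_i:=v(P_i)$.

\begin{lemma}\label{lem:pieces}
The following properties hold for $\Pd$-a.e.\ $\eta$, for all large $L$, all $t$, and all blocks $B$:
\begin{enumerate}[leftmargin=0.8cm,label=(\roman*)]
\item $\max_{x\in\Lambda}|\eta_x|\le(\log L)^{2/3}$ and $\sum_{x\in B}\eta_x^2\le2|B|$;
\item each piece has at most $s$ sites and diameter at most $s$;
\item $\sum_{i:\,P_i\cap B\ne\emptyset}v_i^2\le Cr^2R^2$.
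\end{enumerate}
\end{lemma}

Since $v_i\ge r^2$, part (iii) implies
\begin{equation}\label{eq:sumv}
\sum_{i:\,P_i\cap B\ne\emptyset}v_i\le CR^2\,,\qquad\sum_iv_i\le CV\,,\qquad\sum_iv_i^2\le Cr^2V\,,\qquad M\le\frac{CV}{r^2}\,.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:pieces}]
We check that each property fails with a probability smaller than any power of $L$, so that the Borel--Cantelli lemma applies. For (i) this is a standard Gaussian estimate. Bad cells have bounded range of dependence, and a cell is bad with a probability smaller than any power of $1/\log L$. By Peierls' argument no connected family of bad cells has more than $\log L$ elements. This gives (ii) because $(2r+1)^2\log L\le s$.

\smallskip

\noindent\textit{Part (iii).} We shall show that
\begin{equation}\label{eq:Ev}
\Ed\big[v(P)^2\big]\le Cr^4\qquad\text{for every cell }P\,.
\end{equation}
The variables $v(P)$ of distinct cells are independent and bounded by $Cr^4$. So \eqref{eq:Ev} and Hoeffding's inequality bound the contribution of the good cells by $Cr^2R^2$. Hoeffding's inequality also shows that at most $R^2/s^4$ bad cells have a closure that meets $B$. As $v_i\le s^2$ by (ii), the remaining pieces contribute at most $R^2$.

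\smallskip

\noindent\textit{The bound \eqref{eq:Ev}.} If $x\neq x'$ are in $P$, the covariance of $\sigma_x$ and $\sigma_{x'}$ is at most $m_x(\min\{d_x,|x-x'|\}-1)$. We use this for the pairs with $d_{x'}\le d_x$. There are at most $8r$ sites of $P$ with a given value of $d_x$. By Minkowski's inequality and Lemma~\ref{lem:decay}, the first supremum in $v(P)$ has $L^2(\Pd)$ norm at most
\begin{equation*}
Cr^2+C\sum_{x\in P}r\,d_x\ee^{-c\sqrt{d_x}}\le Cr^2\,.
\end{equation*}

For the second supremum, condition on the spins on a square net of mesh $b:=\lfloor\sqrt r\rfloor$ in $P$. The small rectangles that remain are independent, so the conditional variance of $\phi$ is at most $Cr^2b^2$ by the Efron--Stein inequality. By \eqref{eq:sandwich} the conditional mean of $\phi$ oscillates by at most $Cr^2/b+\sum_xm_x(d'_x-1)$. Here $x$ runs over the sites off the net and $d_x'$ is its distance from the net and the lines. This quantity has $L^4(\Pd)$ norm at most $Cr^2/b$. Hence $\sup\var[\phi]$ has $L^2(\Pd)$ norm at most $Cr^2b^2+Cr^4/b^2\le Cr^3$.
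\end{proof}

From now on we assume that $\eta$ and $L$ satisfy the conclusions of Lemma~\ref{lem:pieces}. Inside a piece we only need the crude cut-width bound \cite{BKMP}, whose short proof we include. Let $\zeta^x$ be the configuration $\zeta$ flipped at $x$.

\begin{lemma}\label{lem:crude}
If $P$ is a piece and $\mu=\mu^\tau_{P,\lambda}$, then for every function $g$
\begin{equation*}
\var_\mu[g]\le L^{o(1)}\sum_{x\in P}\mu\big[(g(\zeta^x)-g(\zeta))^2\big]\,.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
Divide $\Z^2$ into vertical strips of width $\lceil\sqrt s\,\rceil$. By averaging, the strips can be placed so that at most $\sqrt s$ edges of $P$ join different strips. Enumerate $P$ strip by strip, and row by row within a strip. Then at most $C\sqrt s$ edges join an initial segment to the rest of $P$.

Go from $\zeta$ to an independent sample $\zeta'$ by changing the sites in this order. Let $\omega$ agree with $\zeta'$ on an initial segment and with $\zeta$ elsewhere, and let $\bar\omega$ be the opposite hybrid. The map $(\zeta,\zeta')\mapsto(\omega,\bar\omega)$ is a bijection. Since all one-body terms cancel, $\mu[\zeta]\mu[\zeta']\le\ee^{C\sqrt s}\mu[\omega]\mu[\bar\omega]$. The Cauchy--Schwarz inequality gives the claim with the constant $s\,\ee^{C\sqrt s}=L^{o(1)}$.
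\end{proof}

\section{The effect of the particle number constraint}\label{sec:constraint}

\subsection{Local limit estimates}

Fix $t$ and the spins on $G$ and outside $\Lambda$. A \emph{system} $\cS$ consists of some of the pieces and of some additional sites, called \emph{coins}, that carry no field and no interaction. Its total number of sites $|\cS|$ is at most $V$. We denote by $\mu_\lambda$ its grand canonical measure, which is a product over pieces and coins, by $S$ its particle number, and by $\nu_n$ the measure $\mu_\lambda[\,\cdot\,|S=n]$. We call $n$ \emph{admissible} if
\begin{equation*}
\min\{n,|\cS|-n\}\ge\theta V\,.
\end{equation*}

\begin{lemma}\label{lem:llt}
The following properties hold for every system and every admissible $n$:
\begin{enumerate}[leftmargin=0.8cm,label=(\roman*)]
\item there is $\lambda\in[-\lambda_*,\lambda_*]$ with $\mu_\lambda[S]=n$;
\item if $|\lambda|\le\lambda_*$ and $|\mu_\lambda[S]-n|\le10s$, then $c\le\sqrt V\mu_\lambda[S=n]\le C$, and the marginal of $\nu_n$ on any set of at most eight pieces has density $1+O(L^{-1/2})$ with respect to that of $\mu_\lambda$;
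\item if, for each piece $P_i$ of $\cS$, the function $g_i$ depends on $\sigma_{P_i}$ and on independent auxiliary variables attached to $P_i$, then
\begin{equation*}
\var_{\nu_n}\Big[\sum_ig_i\Big]\le\Big(1+\frac CV\sum_{i:\,P_i\subset\cS}v_i\Big)\sum_i\var_{\nu_n}[g_i]\,.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:llt}]
By Lemma~\ref{lem:pieces}(i) at most $\theta V/2$ sites have $|\eta_x|>a_1$. At the other sites, and at the coins, the conditional odds of being occupied lie between $\ee^{\lambda-8J-2\eps a_1}$ and $\ee^{\lambda+8J+2\eps a_1}$. So $\mu_{-\lambda_*}[S]\le\theta V$ and $\mu_{\lambda_*}[S]\ge|\cS|-\theta V$, and (i) follows by continuity.

\smallskip

\noindent\textit{Part (ii).} Let $S'$ be the particle number after the removal of at most eight pieces. Since $|\cS|\ge2\theta V$, what is left contains a set $T$ of at least $\theta V/2$ sites, no two of which interact, that are coins or have $|\eta_x|\le a_1$. Given the other spins, the variables in $T$ are independent and uniformly non-degenerate. Therefore
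\begin{equation}\label{eq:char}
\Big|\mu_\lambda\big[\ee^{\ii zS'}\,\big|\,\sigma_{\cS\setminus T}\big]\Big|\le\ee^{-cVz^2}\qquad\text{for }|z|\le\pi\,,
\end{equation}
and the variance $\Sigma^2$ of $S'$ is at least $cV$. It is at most $CV$ by \eqref{eq:sumv}.

Now $S'$ is a sum of independent variables with values in $[0,s]$. By Esseen's estimate \cite[Chapter V, Lemma 1]{Petrov}, its centered characteristic function differs from $\ee^{-\Sigma^2z^2/2}$ by at most $16s\Sigma^2|z|^3\ee^{-\Sigma^2z^2/3}$ for $|z|\le1/(4s)$. Using \eqref{eq:char} for the other values of $z$, Fourier inversion yields, uniformly in $j$,
\begin{equation*}
\mu_\lambda[S'=j]=\frac{1}{\sqrt{2\pi}\,\Sigma}\exp\Big\{-\frac{(j-\mu_\lambda[S'])^2}{2\Sigma^2}\Big\}+O\Big(\frac sV\Big)\,.
\end{equation*}
The removed pieces change the mean by at most $8s$ and the variance by at most $8s^2$. The density in (ii) is $\mu_\lambda[S'=n-j]/\mu_\lambda[S=n]$, where $j\le8s$ is the number of particles in these pieces. Both claims follow.

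\smallskip

\noindent\textit{Part (iii).} Take $\lambda$ as in (i), center each $g_i$ under $\mu_\lambda$, and let $\|g_i\|$ be its norm in $L^2(\mu_\lambda)$. Then $|\mu_\lambda[g_i\ee^{\ii z|\sigma_{P_i}|}]|\le|z|\sqrt{v_i}\,\|g_i\|$. Fourier inversion, \eqref{eq:char}, and (ii) give for $i\neq j$
\begin{equation*}
\big|\nu_n[g_ig_j]\big|\le C\sqrt{Vv_iv_j}\,\|g_i\|\|g_j\|\int_{\Rl}z^2\ee^{-cVz^2}\mathrm{d}z\le\frac{C\sqrt{v_iv_j}}{V}\|g_i\|\|g_j\|\,.
\end{equation*}
In the same way $|\nu_n[g_i]|\le C\sqrt{v_i/V}\,\|g_i\|$. By (ii) we have $\|g_i\|^2\le2\var_{\nu_n}[g_i]$. We conclude by summing the covariances with the Cauchy--Schwarz inequality.
\end{proof}

The next lemma measures the effect of one more particle.

\begin{lemma}\label{lem:adjacent}
If $n$ and $n+1$ are admissible for a system without coins, then $\cW(\nu_n,\nu_{n+1})\le C\sqrt r$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:adjacent}]
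Choose $\lambda$ with $\mu_\lambda[S]=n$, and let $\phi$ be $1$-Lipschitz with $\mu_\lambda[\phi]=0$. The Efron--Stein inequality and \eqref{eq:sumv} give $\mu_\lambda[\phi^2]\le CrV$. Take $T$ as in the previous proof and condition on $Z:=\sigma_{\cS\setminus T}$. Let $b(j)$ be the conditional probability that $|\sigma_T|=j$. By \eqref{eq:char},
\begin{equation*}
b(j)\le C/\sqrt V\qquad\text{and}\qquad|b(j+1)-b(j)|\le C/V\,.
\end{equation*}

Let $\phi_j$ be the mean of $\phi$ given $Z$ and $|\sigma_T|=j$, extended as a constant to $j\le0$ and to $j\ge|T|$. Independent Bernoulli variables conditioned on their sum increase stochastically with the sum \cite{Efron}, so $|\phi_{j+1}-\phi_j|\le1$. With $j:=n-|Z|$, this implies
\begin{equation*}
\mu_\lambda\big[|\phi_j|\big]\le\mu_\lambda\big[|\phi|\big]+\mu_\lambda\big[|S-n|\big]\le C\sqrt{rV}\,.
\end{equation*}
Put $p_k:=\mu_\lambda[S=k]$ and $e_k:=\mu_\lambda[\phi\,;S=k]$. Then $e_n=\mu_\lambda[b(j)\phi_j]$ and $e_{n+1}=\mu_\lambda[b(j+1)\phi_{j+1}]$, whence
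\begin{equation*}
|e_n|\le C\sqrt r\,,\qquad|e_{n+1}-e_n|\le C\sqrt{r/V}\,,\qquad|p_{n+1}-p_n|\le C/V\,.
\end{equation*}
Since $p_n$ and $p_{n+1}$ are at least $c/\sqrt V$, we get $|e_{n+1}/p_{n+1}-e_n/p_n|\le C\sqrt r$. This is the claim, by Kantorovich duality.
\end{proof}

\subsection{Freezing the grid}

We can now show that, for some $t$, freezing $G_t$ preserves half of the variance.

\begin{proposition}\label{prop:grid}
For every function $f$
\begin{equation*}
\var_\nu[f]\le\frac2r\sum_{t=0}^{r-1}\nu\big[\var_\nu[f\,|\,\sigma_{G_t}]\big]\,.
\end{equation*}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:grid}]
Consider the reversible chain that picks $t$ uniformly and resamples from $\nu[\,\cdot\,|\sigma_{G_t}]$. The claim is that its spectral gap is at least $1/2$. We shall show that, if $\sigma'=\sigma^{xy}$, then for every $t$
\begin{equation}\label{eq:contract}
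\cW\big(\nu[\,\cdot\,|\sigma_{G_t}],\nu[\,\cdot\,|\sigma'_{G_t}]\big)\le Cr^{7/10}\,.
\end{equation}
This suffices. Indeed, the left side vanishes unless $x$ or $y$ is in $G_t$, which happens for at most four values of $t$. Any two configurations with $N$ particles are joined by a Hamming geodesic made of exchanges. So one step of the chain contracts $\cW$ by a factor $Cr^{-3/10}\le1/2$, and this factor bounds all its non-trivial eigenvalues \cite[Theorem 13.1]{LP}.

\smallskip

\noindent\textit{The bound \eqref{eq:contract}.} The two conditional measures are canonical measures of the system made of all the pieces. Their boundary conditions differ in at most two sites, which affect at most eight pieces, and their particle numbers differ by at most one. All the particle numbers below are $N-O(V/r)$, hence admissible.

Choose $\lambda$ by Lemma~\ref{lem:llt}(i) for the first measure. Then Lemma~\ref{lem:llt}(ii) applies to both measures with this $\lambda$. By Lemma~\ref{lem:good}(ii), used at most twice, the two grand canonical laws of the affected pieces are at $\cW$-distance at most
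\begin{equation*}
Cr^{1/5}+16s\exp(-cr^{1/20})\le Cr^{1/5}\,.
\end{equation*}
Passing to the canonical marginals adds $O(sL^{-1/2})$. Couple these marginals optimally, and let $X$ be the resulting Hamming distance. Given the affected pieces, the others form one and the same system, with two particle numbers that differ by at most $X+1$. Lemma~\ref{lem:adjacent} couples them at cost $C(X+1)\sqrt r$. Averaging over $X$ gives \eqref{eq:contract}.
\end{proof}

\subsection{Absence of phase separation}

\begin{proof}[Proof of Theorem \ref{th:flat}]
Take $t=0$ and $k:=\lfloor\sqrt r\rfloor$. Put $\rho_x(\lambda):=\mu^+_{D(x,k),\lambda}[\sigma_x]$ and $\rho(\lambda):=\Ed[\rho_0(\lambda)]$. Apply Hoeffding's inequality on a net of values of $\lambda$ with mesh $1/L$, and use that $|\partial_\lambda\rho_x|\le(2k+1)^2$. For $\Pd$-a.e.\ $\eta$ we find
\begin{equation*}
\sum_{x\in B}\rho_x(\lambda)=\big(\rho(\lambda)+o(1)\big)|B|\qquad\text{and}\qquad\sum_{x\in B}m_x(k)=o(|B|)\,,
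\end{equation*}
uniformly over the blocks $B$ and over $|\lambda|\le\lambda_*$.

Condition on $\sigma_G$ and choose $\lambda$ by Lemma~\ref{lem:llt}(i) for the system of all the pieces. If $d_x>k$, then $|\mu_\lambda[\sigma_x]-\rho_x(\lambda)|\le m_x(k)$, and the other sites are a fraction $O(k/r)$ of each block. So each block has mean density $\rho(\lambda)+o(1)$ under $\mu_\lambda$. Summing over the blocks shows that $\rho(\lambda)=N/V+o(1)$.

The pieces are independent under $\mu_\lambda$ and have at most $s$ sites. Hence the density of a given block differs from $N/V$ by more than $\gamma/2$ with probability at most $2\exp(-c\gamma^2R^2/s^2)$. By Lemma~\ref{lem:llt}(ii), conditioning on the particle number multiplies this by at most $CL$. A union bound takes care of all the blocks. Finally, a square of side at least $(\log L)^{21}$ is a union of blocks up to a vanishing fraction of its sites.
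\end{proof}

\section{A reservoir of free sites}\label{sec:reservoir}

\subsection{Free sites}

We add two independent sources of randomness to the configuration $\sigma$, which has law $\nu$. The joint law at fixed $\eta$ is denoted by $\prob$, with expectation $\Ex$ and variance $\var$. First, mark each site of $\Z^2$ with probability $1/2$, and let $I$ be the set of marked sites of $\Lambda$ with no marked neighbor. Second, attach to each site a uniform variable $U_x\in[0,1]$. Put
\begin{equation*}
h_x(\sigma):=J\sum_{y\sim x}\hat\sigma_y+\eps\eta_x\,,\qquad\alpha_x(\sigma):=\exp\big(-\hat\sigma_xh_x(\sigma)-4J-\eps|\eta_x|\big)\le1\,.
\end{equation*}
The set of \emph{free sites} is $F:=\{x\in I:\,U_x\le\alpha_x(\sigma)\}$. It contains the set
\begin{equation*}
F_0:=\big\{x\in I:\ U_x\le\ee^{-8J-2\eps|\eta_x|}\big\}\,,
\end{equation*}
which is independent of $\sigma$.

Given $I$, the probability of $(\sigma,F)$ is $\nu[\sigma]\prod_{x\in F}\alpha_x(\sigma)\prod_{x\in I\setminus F}(1-\alpha_x(\sigma))$. No two sites of $I$ are adjacent, so the first product cancels all the terms of the energy that involve $F$, and the second does not depend on $\sigma_F$. Therefore
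\begin{equation}\label{eq:uniform}
\text{given $I$, $F$, and $\sigma_{\Lambda\setminus F}$, the particles in $F$ form a uniform subset of $F$.}
\end{equation}

Fix $t$, and let $Y_i$ record the set $F\cap P_i$ and the configuration on $P_i\setminus F$. The same computation, done inside the pieces, shows the following. Given $I$, $\sigma_G$, and some of the $Y_i$, the spins that have not been revealed follow the canonical measure of a system. Its pieces are those with $Y_i$ not revealed, and its coins are the free sites of the other pieces.

We shall discard unlikely events by means of the bound
\begin{equation}\label{eq:discard}
\Ex\big[\var[f|\cF]\,;E\big]\le\Ex[f^2;E]\le\nu[f^2]\,\max_\sigma\prob[E|\sigma]\,,
\end{equation}
valid for every $\sigma$-algebra $\cF$ and every $E\in\cF$. It remains true if, on the left side, $f$ is replaced by its conditional mean given a $\sigma$-algebra that contains $\cF$. This is why the next lemma is uniform in $\sigma$.

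\begin{lemma}\label{lem:many}
Let $\cG$ be the event that $F\setminus G$ contains at least $2\theta V$ occupied sites, at least $2\theta V$ empty sites, and at least $2\theta R^2$ sites of each block. Then $\prob[\cG^{\mathrm c}|\sigma]\le L^{-20}$ for every $\sigma$ with $N$ particles.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:many}]
By Lemma~\ref{lem:pieces}(i) at most a fraction $\delta/4$ of each block has $|\eta_x|>a_0$. Among the sites off $G$ with $|\eta_x|\le a_0$ there are thus at least $\delta V/2$ occupied ones, $\delta V/2$ empty ones, and $R^2/2$ in each block. Each of them belongs to $F_0$ with probability at least $2^{-5}\ee^{-8J-2\eps a_0}=8\theta/\delta$. These events have bounded range of dependence, so Hoeffding's inequality applies.
\end{proof}

We also recall the Poincar\'e inequality of the Bernoulli--Laplace model \cite{DS}. For the uniform measure on the subsets of given cardinality of a set of $K$ sites,
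\begin{equation}\label{eq:BL}
\var[\phi]\le\frac1K\sum_{\{u,v\}}\Ex\big[(\nabla_{uv}\phi)^2\big]\,.
\end{equation}

\subsection{Moving particles}

For $u,v\in\Lambda$ let $\gamma_{uv}$ be the path that goes from $u$ to $v$ first horizontally and then vertically. We begin with a rough estimate, which is good enough at short distances.

\begin{lemma}\label{lem:short}
If $\pi$ is a simple path in $\Lambda$ with $n$ edges and endpoints $u$ and $v$, then
\begin{equation*}
\nu\big[(\nabla_{uv}f)^2\big]\le Cn^3\exp\Big(8\eps\max_{x\in\pi}|\eta_x|\Big)\sum_{e\in\pi}\cD_e(f)\,.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:short}]
By symmetry we may assume that $\sigma_u=1$ and $\sigma_v=0$. Let $u=x_1,\dots,x_k$ be the occupied sites along $\pi$. Move the particle at $x_k$ to $v$, then the one at $x_{k-1}$ to $x_k$, and so on. This produces $\sigma^{uv}$ and uses each edge once. Every intermediate configuration differs from $\sigma$ at most at $v$, at the position of the moving particle, and at two sites $x_j,x_{j+1}$. So its energy differs from that of $\sigma$ by at most $32J+8\eps\max_\pi|\eta_x|$, and a given transition is used by at most $Cn^2$ configurations $\sigma$. The Cauchy--Schwarz inequality concludes the proof.
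\end{proof}

Between free sites we obtain the diffusive order. Put
\begin{equation*}
\cT(f):=\frac1V\sum_{u,v\in\Lambda}\Ex\big[(\nabla_{uv}f)^2;\,u,v\in F\big]\,.
\end{equation*}

\begin{lemma}\label{lem:long}
For $\Pd$-a.e.\ $\eta$, for all large $L$, and for all $\tau$, $N$, and $f$
\begin{equation*}
\cT(f)\le CL^2\cD(f)+4L^{-18}\nu[f^2]\,.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:long}]
For a path $\pi$ with $n$ edges put $w(\pi):=n^6\exp(8\eps\max_\pi|\eta_x|)$. The free sites cut $\gamma_{uv}$ into subpaths $\pi_1,\pi_2,\dots$, and we let $W_{uv}:=\sum_jw(\pi_j)$. We shall show that there is a constant $C_0$ such that, for $\Pd$-a.e.\ $\eta$ and large $L$,
\begin{equation}\label{eq:resistance}
\prob[W_{uv}>C_0L\,|\,\sigma]\le L^{-20}\qquad\text{for all }u,v,\sigma,\tau\,.
\end{equation}

The lemma follows from this. Write $\nabla_\pi$ for the exchange of the endpoints of $\pi$. If $u,v\in F$, the exchange of $u$ and $v$ is a product of the exchanges of the endpoints of the $\pi_j$, each used at most twice. By \eqref{eq:uniform} all of them preserve the law of $\sigma$ given $F$. Thus, by the Cauchy--Schwarz inequality,
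\begin{equation*}
\Ex\big[(\nabla_{uv}f)^2\big|F\big]\le4W_{uv}\sum_j\frac{\Ex[(\nabla_{\pi_j}f)^2|F]}{w(\pi_j)}\,.
\end{equation*}
The left side is also at most $4\Ex[f^2|F]$, and we use this bound when $W_{uv}>C_0L$. Otherwise we extend the sum to all the subpaths of $\gamma_{uv}$. An edge lies in at most $n$ subpaths with $n$ edges, so Lemma~\ref{lem:short} yields
\begin{equation*}
\Ex\big[(\nabla_{uv}f)^2;\,u,v\in F\big]\le CL\sum_{n\ge1}\frac1{n^2}\sum_{e\in\gamma_{uv}}\cD_e(f)+4L^{-20}\nu[f^2]\,.
\end{equation*}
It remains to sum over $u$ and $v$, noting that an edge lies in at most $L^3$ paths $\gamma_{uv}$.

\smallskip

\noindent\textit{The bound \eqref{eq:resistance}.} Cut $\gamma_{uv}$ at the sites of $F_0$, and let $\pi(e)$ be the subpath that contains the edge $e$. Since $F_0\subset F$ we have $W_{uv}\le\sum_{e\in\gamma_{uv}}w(\pi(e))$, and this sum depends neither on $\sigma$ nor on $\tau$.

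Average now over $\eta$ as well. Then $F_0$ has positive density and bounded range of dependence, so the length of $\pi(e)$ has an exponential tail. By the Cauchy--Schwarz inequality the mean of $w(\pi(e))$ is bounded. Replace $w(\pi(e))$ by $0$ if $\pi(e)$ is longer than $(\log L)^2$ or contains a site with $|\eta_x|>(\log L)^{2/3}$. The truncated variables are bounded by $L^{o(1)}$ and have range of dependence $O((\log L)^2)$. Both the probability that some variable is truncated and, by Hoeffding's inequality, the probability that some truncated sum exceeds $C_0L$ are smaller than any power of $L$. Markov's inequality and the Borel--Cantelli lemma give \eqref{eq:resistance}.
\end{proof}

\subsection{Decoupling the pieces}

Let $\cY$ be the $\sigma$-algebra generated by $I$, $\sigma_G$, and $Y_1,\dots,Y_M$, and let $\cY_i$ be the same with $Y_i$ left out. Put $\bar f:=\Ex[f|\cY]$. The reservoir makes the $Y_i$ so weakly dependent that an Efron--Stein inequality holds.

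\begin{lemma}\label{lem:tensor}
For every function $f$
\begin{equation*}
\Ex\big[\var[\bar f\,|\,I,\sigma_G]\big]\le C\sum_{i=1}^M\Ex\big[\var[\bar f\,|\,\cY_i]\big]+CL^{-17}\nu[f^2]\,.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:tensor}]
Starting from $I$ and $\sigma_G$, reveal the $Y_i$ one at a time, choosing each index uniformly among those that are left. Let $\cF_m$ be the information available when $m$ indices are left, and put $E_m:=\Ex[\var[\bar f|\cF_m]]$. With $g_i:=\Ex[\bar f|\cF_m,Y_i]$ we have
\begin{equation*}
E_m-E_{m-1}=\frac1m\,\Ex\bigg[\sum_{i\text{ left}}\var[g_i|\cF_m]\bigg]\,.
\end{equation*}

Given $\cF_m$ the remaining spins form a system that contains $F\setminus G$. Suppose first that its particle number is admissible. By \eqref{eq:sumv} the $m$ remaining pieces satisfy $\sum v_i\le C\sqrt{mr^2V}$. So Lemma~\ref{lem:llt}(iii) holds with the constant $1+\epsilon_m$, where $\epsilon_m:=C\sqrt{mr^2/V}$. The sum $\sum_i\var[g_i|\cF_m]$ is the conditional covariance of $\bar f$ and $\sum_ig_i$. By the Cauchy--Schwarz inequality it is therefore at most $(1+\epsilon_m)\var[\bar f|\cF_m]$.

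The particle number can fail to be admissible only on $\cG^{\mathrm c}$. In that case we use $\var[g_i|\cF_m]\le\var[\bar f|\cF_m]$, together with \eqref{eq:discard} and Lemma~\ref{lem:many}. Altogether, for $m\ge2$,
\begin{equation*}
\Big(1-\frac{\epsilon_m}{m-1}\Big)\frac{E_m}{m}\le\frac{E_{m-1}+L^{-20}\nu[f^2]}{m-1}\,.
\end{equation*}
The ratios $\epsilon_m/(m-1)$ are $o(1)$, and their sum over $m\le M$ is at most $C\sqrt{Mr^2/V}\le C$. Iteration gives $E_M\le CME_1+CM(1+\log M)L^{-20}\nu[f^2]$. This is the claim, since $ME_1=\sum_i\Ex[\var[\bar f|\cY_i]]$.
\end{proof}

\subsection{One piece in contact with the reservoir}

For each piece $P_i$ choose a block $B_i$ that meets it. The following estimate separates the slow relaxation inside $P_i$ from the transport of particles across the box.

\begin{lemma}\label{lem:one}
For every $i$ and every function $f$
\begin{align*}
\Ex\big[\var[\bar f\,|\,\cY_i]\big]\le{}&\frac{Cv_i}{R^2V}\sum_{u\in B_i}\sum_{v\in\Lambda}\Ex\big[(\nabla_{uv}f)^2;\,u,v\in F\big]\\
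&+L^{o(1)}\sum_{x\in P_i}\sum_{u\in B_i}\nu\big[(\nabla_{xu}f)^2\big]+L^{-20}\nu[f^2]\,.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:one}]
Throughout the proof we condition on $\cY_i$ and omit this from the notation. What remains is the configuration $\zeta$ in $P_i$ and the coins in $F':=F\setminus(G\cup P_i)$. Let $n$ be their total particle number, and put $K:=|F'|$, $Q:=F'\cap B_i$, and $q:=|Q|$. On $\cG$ we have
\begin{equation*}
\min\{n,K-n\}\ge\theta V\qquad\text{and}\qquad\theta R^2\le q\le4R^2\,.
\end{equation*}
These conditions are $\cY_i$-measurable. By \eqref{eq:discard} we may assume them, at the price of the last term in the statement. Note that then $s\le q^{1/10}$.

Let $k:=|\sigma_Q|$, and define $\Phi(\zeta,k):=\Ex[f|\zeta,k]$ and $g(\zeta):=\Ex[f|\zeta]$. Since $Y_i$ is a function of $\zeta$ and of independent uniform variables, $\bar f$ is a conditional mean of $g$. So it is enough to bound $\var[g]$.

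Put $p:=n/K$ and $\lambda:=\log(p/(1-p))$, so that $|\lambda|\le\lambda_*$. Let $\mu$ be the grand canonical measure of $P_i$ at this $\lambda$, and let $b$ be the binomial law with parameters $q$ and $p$. The probability of $(\zeta,k)$ is proportional to $\mu[\zeta]\ee^{-\lambda|\zeta|}\binom qk\binom{K-q}{n-|\zeta|-k}$. For $0\le j\le q+s$ we have $\binom{K-q}{n-j}=\binom{K-q}{n}\ee^{\lambda j}(1+O(q^2/V))$. Therefore
\begin{equation}\label{eq:product}
\prob[\zeta,k]=\big(1+O(1/L)\big)\,\mu[\zeta]\,b(k)\,.
\end{equation}

\smallskip

\noindent\textit{Shifting the number of particles in $Q$.} Let $\tilde b$ be $b$ conditioned on $|k-pq|\le q^{2/3}$. If $|\Delta|\le s$ and $|k-pq|\le2q^{2/3}$, the formula for the ratio of consecutive binomial weights gives
\begin{equation}\label{eq:ratio}
\Big|\log\frac{b(k-\Delta)}{b(k)}\Big|\le\frac{C|\Delta|\,(|k-pq|+|\Delta|)}{q}\le1\,.
\end{equation}
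Since $b$ has Gaussian tails, it follows that $\sum_k(\tilde b(k-\Delta)-b(k))^2/b(k)\le C(1+\Delta^2)/q$. Put $\Psi(\zeta):=\var_b[\Phi(\zeta,\cdot)]$. By \eqref{eq:product} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:shift}
\Big(\sum_k\tilde b(k)\Phi(\zeta,k+\Delta)-g(\zeta)\Big)^2\le\frac{C(1+\Delta^2)}{q}\Psi(\zeta)\,.
\end{equation}

Sample $\zeta$ from $\mu$. Independently, sample $\zeta'$ from $\mu$ conditioned on its particle number being within $\sqrt{2v_i}$ of the mean, an event of probability at least $1/2$. Then $\Delta:=|\zeta|-|\zeta'|$ has second moment at most $3v_i$ \emph{for each value of} $\zeta'$. By \eqref{eq:product}, $\var[g]$ is at most twice the mean of $(g(\zeta)-g(\zeta'))^2$. We apply \eqref{eq:shift} to $\zeta$ with no shift, and to $\zeta'$ with the shift $\Delta$. Changing variable to $j:=k+|\zeta|$ and using \eqref{eq:ratio}, we find
\begin{equation}\label{eq:split}
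\var[g]\le\frac{Cv_i}{q}\,\mu[\Psi]+C\sum_{|j-pq|\le q^{2/3}+s}b(j)\,\var_\mu\big[\Phi(\zeta,j-|\zeta|)\big]\,.
\end{equation}

\smallskip

\noindent\textit{The first term in \eqref{eq:split}.} Fix $\zeta$ and apply \eqref{eq:BL} on $F'$ to the function $\Phi(\zeta,|\sigma_Q|)$. Only the pairs with $u\in Q$ and $v\in F'\setminus Q$ contribute. This function is the average of $f$ over the permutations of $Q$ and of $F'\setminus Q$. The quadratic form given by those pairs is convex and invariant under these permutations, so averaging does not increase it. With \eqref{eq:product} we get
\begin{equation*}
\mu[\Psi]\le\frac CK\sum_{u\in Q}\sum_{v\in F'\setminus Q}\Ex\big[(\nabla_{uv}f)^2\big]\,.
\end{equation*}
This yields the first term in the statement.

\smallskip

\noindent\textit{The second term in \eqref{eq:split}.} Apply Lemma~\ref{lem:crude} to $\zeta\mapsto\Phi(\zeta,j-|\zeta|)$. Given $\zeta$, $k=j-|\zeta|$, and $x\in P_i$, exchange $x$ with a site chosen uniformly among the $u\in Q$ with $\sigma_u\ne\zeta_x$. Such sites exist because $0<k<q$. The result has the conditional law of the configuration given $\zeta^x$ and $|\sigma_Q|=j-|\zeta^x|$. By Jensen's inequality,
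\begin{equation*}
\big(\Phi(\zeta^x,j-|\zeta^x|)-\Phi(\zeta,k)\big)^2\le\sum_{u\in Q}\Ex\big[(\nabla_{xu}f)^2\,\big|\,\zeta,k\big]\,.
\end{equation*}
Moreover $b(j)\mu[\zeta]\le C\prob[\zeta,k]$ by \eqref{eq:product} and \eqref{eq:ratio}. So the second term in \eqref{eq:split} is at most $L^{o(1)}\sum_{x\in P_i}\sum_{u\in Q}\Ex[(\nabla_{xu}f)^2]$. Averaging over $\cY_i$ completes the proof.
\end{proof}

\subsection{The spectral gap}

We now put the estimates together.

\begin{proof}[Proof of Theorem \ref{th:gap}]
Take $\eta$ and $L$ for which Lemmas~\ref{lem:pieces} and~\ref{lem:long} hold. Neither involves a restriction on $\tau$ or $N$.

\smallskip

\noindent\textit{Lower bound.} Let $\nu[f]=0$ and fix $t$. Since $I$ is independent of $\sigma$,
\begin{equation*}
\nu\big[\var_\nu[f|\sigma_G]\big]=\Ex\big[\var[f|\cY]\big]+\Ex\big[\var[\bar f|I,\sigma_G]\big]\,.
\end{equation*}
Given $\cY$, the particles are uniform on $F\setminus G$. By \eqref{eq:BL}, \eqref{eq:discard}, and Lemma~\ref{lem:many}, the first term is at most $C\cT(f)+L^{-20}\nu[f^2]$.

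For the second term we combine Lemmas~\ref{lem:tensor} and~\ref{lem:one}. By the first bound in \eqref{eq:sumv}, the exchanges between free sites add up to at most $C\cT(f)$. The other exchanges involve sites at distance at most $CR$, and each ordered pair appears at most once. By Lemmas~\ref{lem:short} and~\ref{lem:pieces}(i) they add up to at most $L^{o(1)}\cD(f)$. All these bounds are uniform in $t$. So Proposition~\ref{prop:grid} and Lemma~\ref{lem:long} give
\begin{equation*}
\nu[f^2]\le C\cT(f)+L^{o(1)}\cD(f)+CL^{-17}\nu[f^2]\le CL^2\cD(f)+CL^{-17}\nu[f^2]\,.
\end{equation*}
For large $L$ the last term is absorbed by the left side.

\smallskip

\noindent\textit{Upper bound.} Let $f:=\sum_{x\in\Lambda}\phi_x\sigma_x$ with $\phi_x:=x_1/L$, so that $\cD(f)\le1$. Suppose that $F\setminus G$ has $K$ sites and $n$ particles, and let $\bar\phi$ be the average of $\phi$ over this set. Then
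\begin{equation*}
\var[f|\cY]=\frac{n(K-n)}{K(K-1)}\sum_{u\in F\setminus G}(\phi_u-\bar\phi)^2\,.
\end{equation*}
On $\cG$ the prefactor is at least $\theta^2$, and $F\setminus G$ has at least $cV$ sites in each of the regions $\{\phi\le1/4\}$ and $\{\phi\ge3/4\}$. Hence $\var_\nu[f]\ge cV$ by Lemma~\ref{lem:many}, and $\gap^\tau_{L,N}\le C/L^2$.
\end{proof}

\end{document}
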